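\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\de}{\partial_{\rm e}}
\newcommand{\Atinfty}{A_{\rm t}^{\infty}}
\newcommand{\Atcentral}{A_{{\rm t}\infty}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Extreme boundaries of trace spaces and the uniform McDuff property}
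\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a unital separable simple infinite-dimensional nuclear C$^*$-algebra with a tracial state. We prove that $A$ is uniformly McDuff if the extreme boundary of its trace space is $\sigma$-compact and has property C. Conversely, every Polish space which is not $\sigma$-compact, or which contains the Hilbert cube, is the extreme boundary for such an algebra without uniform property $\Gamma$. Thus a finite-dimensional boundary forces the uniform McDuff property exactly when it is $\sigma$-compact. As an application, we obtain a non-trivial W$^*$-bundle over the Hilbert cube whose fibres are all the hyperfinite II$_1$ factor.
\end{abstract}

\section{Introduction}\label{Sec1}

For a unital C$^*$-algebra $A$ we write $T(A)$ for its trace space, $\de T(A)$ for the extreme boundary, and $\|a\|_\tau=\tau(a^*a)^{1/2}$. Put
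\[
\Atinfty=\ell^\infty(\N,A)\big/\{(a_n)_n:\ \lim_{n}\max_{\tau\in T(A)}\|a_n\|_\tau=0\},\qquad \Atcentral=\Atinfty\cap A'.
\]
A separable $A$ is \emph{uniformly McDuff} if every matrix algebra $M_k$ embeds unitally into $\Atcentral$. This implies uniform property $\Gamma$ \cite{CETW}. Sato \cite{Sato} proved that a unital separable simple infinite-dimensional nuclear C$^*$-algebra is uniformly McDuff when $\de T(A)$ is non-empty, compact and finite-dimensional; see also the independent work \cite{KR,TWW}. We determine what compactness can be replaced by, and show that the dimension hypothesis can be weakened but not removed.

A space has \emph{property C} if, for every sequence of open covers $\cU_n$, there are families $\cV_n$ of pairwise disjoint open sets such that $\cV_n$ refines $\cU_n$ and $\bigcup_n\cV_n$ is a cover. The property passes to closed subspaces. All finite-dimensional and all countable-dimensional separable metric spaces have it, and so do some compacta which are not countable-dimensional \cite[Chapter 6]{Eng}.

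\begin{theorem}\label{MainThm}
Let $E$ be a non-empty Polish space, and let $\mathcal C(E)$ be the class of unital separable simple infinite-dimensional nuclear C$^*$-algebras $A$ with $\de T(A)$ homeomorphic to $E$.
\begin{enumerate}
\item If $E$ is $\sigma$-compact and has property C, then every $A\in\mathcal C(E)$ is uniformly McDuff.
\item Suppose that $E$ is not $\sigma$-compact, or that $E$ contains a copy of the Hilbert cube. Then for any $0<\eps<1/2$ there is an approximately subhomogeneous $A\in\mathcal C(E)$ such that
\begin{equation}\label{EqVar}
\min_{\tau\in T(A)}\|a-\tau(a)1\|_\tau\le\eps\quad\text{for every self-adjoint contraction }a\in A.
\end{equation}
This $A$ does not have uniform property $\Gamma$, and no $M_k$ with $k\ge2$ embeds unitally even into $\Atinfty$.
\end{enumerate}
\end{theorem}

In particular, the conclusion of Sato's theorem can fail for a zero-dimensional boundary, and it can fail for a compact boundary. We record two consequences.

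\begin{corollary}\label{CorIff}
For a non-empty Polish space $E$ which is finite-dimensional, or more generally has property C, the following are equivalent:
\begin{enumerate}
\item Every $A\in\mathcal C(E)$ is uniformly McDuff.
\item Every $A\in\mathcal C(E)$ has uniform property $\Gamma$.
\item $E$ is $\sigma$-compact.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{CorBundle}
There is a strictly separable W$^*$-bundle over the Hilbert cube which is not trivial, although all its fibres are isomorphic to the hyperfinite II$_1$ factor $\mathcal R$.
\end{corollary}

Ozawa \cite{Oza} showed that such bundles are trivial over a finite-dimensional base. Corollary \ref{CorBundle} answers in the negative the question of whether this holds over every base; see \cite{STW,Mom} for the question, and \cite{Mom} for a bundle with a different fixed fibre which is not locally trivial.

Non-compact boundaries were treated, with the aim of deducing $\mathcal Z$-stability from comparison, by Zhang \cite{Zha} for tight simplices with finite-dimensional boundary and by Lin \cite{Lin} for $\sigma$-compact countable-dimensional boundaries. Evington and Schafhauser \cite{ES} obtained uniform property $\Gamma$ for compact finite-dimensional boundaries without nuclearity, assuming it in each fibre. Strict comparison is now known to imply $\mathcal Z$-stability for simple separable non-elementary nuclear C$^*$-algebras with any trace space \cite{EHSSTW,Thi,OAI}. Sato's theorem, however, assumes no comparison, and it does need some hypothesis: Toms \cite{Toms} constructed a simple AH algebra without uniform property $\Gamma$. His obstruction is a Thom--Porteous class which prevents two projections from being equivalent, and his theorem does not prescribe the boundary. Our obstruction lies in stable cohomotopy and prevents the unit from being divided.

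Theorem \ref{MainThm} leaves one class of spaces undecided, namely the $\sigma$-compact spaces which fail property C and contain no Hilbert cube.

\section{Joins of almost commuting order zero maps}\label{Sec2}

Two commuting matrix algebras can be joined by a path from the identity to the flip. This device is familiar from \cite{HRW} and \cite[Lemma 2.1]{Sato}. The purpose of this section is to join any finite number of almost commuting maps, with tolerances fixed before that number is known.

Fix $k\in\N$. By an \emph{order zero map} we mean a completely positive contraction on $M_k$ which preserves orthogonality. Such maps correspond to $*$-homomorphisms on $C_0((0,1],M_k)$ \cite{WZ}, and they lift along quotient maps because this cone is projective \cite{Lor}. We write
\[
\|[\varphi,a]\|=\sup_{\|x\|\le1}\|[\varphi(x),a]\|,\qquad
\|[\varphi,\psi]\|=\sup_{\|y\|\le1}\|[\varphi,\psi(y)]\|.
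\]

\begin{lemma}\label{LemTwo}
For every $\eta>0$ there is $\delta>0$ with the following property. If $\varphi,\psi$ are order zero maps into a unital C$^*$-algebra $C$ and $\|[\varphi,\psi]\|\le\delta$, then there is an order zero map $\theta:M_k\to C$ such that
\begin{enumerate}
\item $\|1-\theta(1)-(1-\varphi(1))(1-\psi(1))\|\le\eta$,
\item $\|[\theta,a]\|\le\eta$ for every contraction $a\in C$ with $\|[\varphi,a]\|\le\delta$ and $\|[\psi,a]\|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\varphi$ and $\psi$ commute. They induce a unital $*$-homomorphism on the tensor product of two unitized cones, which is
\[
\{f\in C([0,1]^2,M_k\otimes M_k):\ f(s,0)\in M_k\otimes1,\ f(0,t)\in1\otimes M_k\text{ for all }s,t\}.
\]
Let $(u_r)_{r\in[0,1]}$ be a path of unitaries from $1$ to the flip. The formula
\[
x\longmapsto\big((s,t)\mapsto(s+t-st)\Ad u_{t/(s+t)}(x\otimes1)\big),
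\]
with value $0$ at the origin, defines an order zero map into this algebra. Hence there is an order zero map $\theta$ into $C^*(1,\varphi(M_k),\psi(M_k))$ with $1-\theta(1)=(1-\varphi(1))(1-\psi(1))$.

Now suppose that $(C_n,\varphi_n,\psi_n)$ is a counterexample for $\delta=1/n$. The induced maps into $\prod C_n/\bigoplus C_n$ commute. Form $\theta$ as above and lift it to order zero maps $\theta_n:M_k\to C_n$. For large $n$ the map $\theta_n$ satisfies (i), so (ii) fails for some contraction $a_n$. But $(a_n)_n$ commutes with both induced maps, and therefore with $\theta$. Thus $\|[\theta_n,a_n]\|\to0$, a contradiction.
\end{proof}

\begin{proposition}\label{PropJoin}
For every $\eps>0$ there are $\delta_1,\delta_2,\ldots>0$ with the following property. Let $F$ be a set of contractions in a unital C$^*$-algebra $C$, let $N\in\N$, and let $\varphi_1,\dots,\varphi_N:M_k\to C$ be order zero maps such that
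\begin{equation}\label{EqComm}
\|[\varphi_n,a]\|\le\delta_n\quad(a\in F),\qquad\|[\varphi_n,\varphi_m]\|\le\delta_n\quad(m<n).
\end{equation}
Then there is an order zero map $\theta:M_k\to C$ with $\|[\theta,a]\|\le\eps$ for $a\in F$ and
\[
\|1-\theta(1)-(1-\varphi_1(1))\cdots(1-\varphi_N(1))\|\le\eps.
\]
\end{proposition}

\begin{proof}
Put $\eta_1=\eps/2$. Let $\eta_{n+1}\le\eta_n/2$ be a number $\delta$ given by Lemma \ref{LemTwo} for $\eta_n$, and set $\delta_n=\eta_{n+1}$. Let
\[
F_n=F\cup\{\varphi_m(x):m<n,\ \|x\|\le1\}.
\]
We join the maps in descending order, starting with $\theta_{N+1}=0$. Suppose that $\|[\theta_{n+1},a]\|\le\eta_{n+1}$ for all $a\in F_{n+1}$. Then $\|[\varphi_n,\theta_{n+1}]\|\le\eta_{n+1}$, and both maps commute with $F_n$ to within $\eta_{n+1}$. The lemma gives $\theta_n$ with $\|[\theta_n,a]\|\le\eta_n$ for $a\in F_n$ and
\[
\|1-\theta_n(1)-(1-\varphi_n(1))(1-\theta_{n+1}(1))\|\le\eta_n.
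\]
Since $\sum_n\eta_n\le\eps$, we may take $\theta=\theta_1$.
\end{proof}

\section{Central sequences on subsets of the extreme boundary}\label{Sec3}

In this section we produce central order zero maps on compact sets with property C, and then on countable unions of such sets. Throughout, $A$ is unital, separable, simple, infinite-dimensional and nuclear, $T(A)\neq\emptyset$, and $k$ is fixed. Put $A^\infty=\ell^\infty(\N,A)/c_0(\N,A)$ and $A_\infty=A^\infty\cap A'$. For $K\subset T(A)$, the formula
\[
\|(b_j)_j\|_K=\limsup_j\sup_{\tau\in K}\|b_j\|_\tau
\]
defines a seminorm on $A^\infty$ whose kernel is a closed ideal.

\begin{definition}
A subset $K\subset T(A)$ is a \emph{McDuff set} if, for every finite set $F$ of contractions in $A$ and every $\eps>0$, there is an order zero map $\varphi:M_k\to A$ with $\|[\varphi,a]\|\le\eps$ for $a\in F$ and $\|1-\varphi(1)\|_\tau\le\eps$ for $\tau\in K$.
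\end{definition}

Matui and Sato deduced from Connes' theorem that $\{\tau\}$ is a McDuff set for each $\tau\in\de T(A)$; see the proof of \cite[Lemma 3.3]{MS}, or \cite[Theorem 3.3]{KR}. The next lemma is a variant of \cite[Lemma 4.2]{Sato} in which the whole boundary need not be compact.

\begin{lemma}\label{LemCut}
If $K_1,\dots,K_r$ are disjoint compact subsets of $\de T(A)$, then there are pairwise orthogonal positive contractions $e_1,\dots,e_r\in A_\infty$ with $\|1-e_i\|_{K_i}=0$.
\end{lemma}

\begin{proof}
A continuous function on a compact set of extreme points of a simplex has a continuous affine extension of the same norm \cite[Theorem II.3.12]{Alf}. So there are $f_i\in\Aff T(A)$ with $0\le f_i\le1$, equal to $1$ on $K_i$ and to $0$ on $K_l$ for $l\ne i$. By Cuntz--Pedersen theory \cite{CP}, $f_i$ is a uniform limit of functions $\tau\mapsto\tau(b)$ with $b$ a positive contraction. By \cite[Proposition 3.1, Corollary 3.3]{Sato}, averages of unitary conjugates of $b$ can be chosen to form a central sequence. A diagonal choice gives positive contractions $b_i\in A_\infty$ with $\|1-b_i\|_{K_i}=0$ and $\|b_i\|_{K_l}=0$ for $l\neq i$.

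The self-adjoint element $h=\sum_l l\,b_l$ satisfies $\|h-i\cdot 1\|_{K_i}=0$. Put $e_i=g_i(h)$, where the $g_i:\mathbb R\to[0,1]$ are continuous, have disjoint supports, and satisfy $g_i(i)=1$.
\end{proof}

\begin{proposition}\label{PropC}
Every compact subset $K\subset\de T(A)$ with property C is a McDuff set.
\end{proposition}

\begin{proof}
Fix $F$ and $\eps$, and take $(\delta_n)_n$ from Proposition \ref{PropJoin}. Points of $K$ are McDuff sets and $K$ is compact. So we can choose, inductively in $n$, finite open covers $\cU_n$ of $K$ and order zero maps $\varphi_{n,U}:M_k\to A$ for $U\in\cU_n$ such that
\begin{align*}
&\|[\varphi_{n,U},a]\|\le\delta_n\quad(a\in F),\qquad
\|[\varphi_{n,U},\varphi_{m,U'}]\|\le\delta_n\quad(m<n,\ U'\in\cU_m),\\
&\|1-\varphi_{n,U}(1)\|_\tau<\eps\quad(\tau\in U).
\end{align*}
Apply property C to $(\cU_n)_n$, pass to a finite subcover, and shrink it to a closed cover. After grouping its members, we obtain $N\in\N$ and compact sets $K_{n,U}\subset U$, for $n\le N$ and $U\in\cU_n$, which cover $K$ and are pairwise disjoint for each fixed $n$.

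For each $n$, Lemma \ref{LemCut} gives orthogonal positive contractions $e_{n,U}\in A_\infty$ with $\|1-e_{n,U}\|_{K_{n,U}}=0$. Passing to subsequences successively in $n$, we arrange that all these elements commute. Then
\[
\varphi_n=\sum_{U\in\cU_n}e_{n,U}\,\varphi_{n,U}:M_k\to A^\infty
\]
is an order zero map. For $a\in A$ and $x,y\in M_k$ we have
\begin{align*}
[\varphi_n(x),a]&=\sum_Ue_{n,U}[\varphi_{n,U}(x),a],\\
[\varphi_n(x),\varphi_m(y)]&=\sum_{U,U'}e_{n,U}e_{m,U'}[\varphi_{n,U}(x),\varphi_{m,U'}(y)].
\end{align*}
Each sum has orthogonal terms, so \eqref{EqComm} holds. Let $\theta:M_k\to A^\infty$ be given by Proposition \ref{PropJoin}.

Modulo the kernel of $\|\cdot\|_{K_{n,U}}$ we have $e_{n,U}=1$, and hence $e_{n,U'}=0$ for $U'\ne U$. Therefore $\|1-\varphi_n(1)\|_{K_{n,U}}\le\eps$, which gives $\|1-\theta(1)\|_{K_{n,U}}\le2\eps$. There are finitely many sets $K_{n,U}$, so $\|1-\theta(1)\|_K\le2\eps$. Lift $\theta$ to a sequence of order zero maps into $A$. Any sufficiently late term satisfies the definition with $3\eps$ in place of $\eps$.
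\end{proof}

\begin{proposition}\label{PropSum}
If $\de T(A)$ is covered by countably many McDuff sets, then $T(A)$ is a McDuff set.
\end{proposition}

\begin{proof}
Let $K_1,K_2,\ldots$ be the sets. Fix $F$ and $\eps$, and take $(\delta_n)_n$ from Proposition \ref{PropJoin}. Choose inductively order zero maps $\varphi_n:M_k\to A$, $n\in\N$, which satisfy \eqref{EqComm} and $\|1-\varphi_n(1)\|_\tau\le\eps$ for $\tau\in K_n$. Put
\[
c_N=(1-\varphi_1(1))\cdots(1-\varphi_N(1)),\qquad g_N(\tau)=\tau(c_Nc_N^*).
\]
The $g_N$ form a decreasing sequence in $\Aff T(A)$, and $g_N\le\eps^2$ on $K_n$ for $N\ge n$. Their infimum is affine and upper semicontinuous, and it is at most $\eps^2$ on $\de T(A)$. By Bauer's maximum principle it is at most $\eps^2$ everywhere. By compactness of $T(A)$, some $N$ satisfies $g_N<4\eps^2$ on $T(A)$. Proposition \ref{PropJoin} now gives $\theta$ with $\|[\theta,a]\|\le\eps$ for $a\in F$ and $\|1-\theta(1)\|_\tau\le3\eps$ for all $\tau\in T(A)$.
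\end{proof}

\section{Vector bundles and equivariant stable cohomotopy}\label{Sec4}

We turn to the examples. In this section we construct a sequence of vector bundles whose finite tensor products have no nowhere scalar self-adjoint endomorphism. Tensor products of bundles over infinite products of spaces appear in \cite{HRW}, where characteristic classes supply the obstruction. We use instead the Segal conjecture, proved by Carlsson \cite{Car}. Its use for theorems of Borsuk--Ulam type is known from work of Bartsch \cite{Bar}.

For a finite group $G$, a real representation $V$ and a finite $G$-CW complex $Y$, let
\[
\pi_G^V(Y)=\colim_U\,[S^U\wedge Y_+,S^{U\oplus V}]^G,
\]
where $U$ runs over the finite-dimensional real representations and $S^U$ is the one-point compactification. This is a module over the Burnside ring $\mathbb A(G)=\pi_G^0({\rm pt})$. The \emph{Euler class} $e(V)\in\pi^V_G(Y)$ is represented by $Y_+\to S^0\subset S^V$. If there is a $G$-map $f:Y\to V\setminus\{0\}$, then the homotopy $tf$, $0\le t\le\infty$, shows that $e(V)=0$.

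For $u\in\mathbb A(G)$ and $K\le G$, write $|u^K|$ for the mark of $u$ at $K$, that is, its virtual number of $K$-fixed points. The marks embed $\mathbb A(G)$ in a finite product of copies of $\Z$, with cokernel annihilated by $|G|$ \cite[Chapter 1]{tD}.

We need the Segal conjecture for families \cite{AHJM}. Let $\mathcal F$ be a family of subgroups of a finite group $\Gamma$, with universal space $E\mathcal F$, and let $I=\{u\in\mathbb A(\Gamma):|u^K|=0\text{ for }K\in\mathcal F\}$. Let $Y$ be a finite $\Gamma$-CW complex and $M=\pi_\Gamma^V(Y)$. The theorem says that the projection $Y\times E\mathcal F\to Y$ induces a pro-isomorphism
\[
\{M/I^NM\}_N\longrightarrow\{\pi_\Gamma^V(Y\times L)\}_L,
\]
where $L$ runs over the finite subcomplexes of $E\mathcal F$. (Degree $V$ follows from integer degrees by induction over the cells of the finite $\Gamma$-spectrum $Y_+\wedge S^{-V}$.) In particular, for each $N$ the quotient map $M\to M/I^NM$ factors through the pull-back $M\to\pi_\Gamma^V(Y\times L)$ for some $L$.

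\begin{lemma}\label{LemSegal}
Let $G$ be a finite group, $H$ a finite $2$-group, $V$ a real representation of $G\times H$, and $Y$ a finite $G$-CW complex. If $e(V^H)\notin2\pi_G^{V^H}(Y)$, then there is a finite free $H$-CW complex $L$ such that $e(V)\notin2\pi_{G\times H}^V(Y\times L)$.
\end{lemma}

\begin{proof}
Let $\Gamma=G\times H$, with $H$ acting trivially on $Y$, and let $\mathcal F$ consist of the subgroups of $G\times1$. Then $EH$, with trivial $G$-action, is a model for $E\mathcal F$. Passing to $H$-fixed points defines a ring homomorphism $\mathbb A(\Gamma)\to\mathbb A(G)$, $u\mapsto u^H$, and a compatible homomorphism
\[
\Phi:M=\pi_\Gamma^V(Y)\longrightarrow M'=\pi_G^{V^H}(Y),\qquad\Phi(e(V))=e(V^H).
\]
Since $H$ is a $2$-group, for $u\in I$ and $K\le G$ we have
\[
|(u^H)^K|=|u^{K\times H}|\equiv|u^{K\times1}|=0\pmod2.
\]
Choose $N$ such that $2^N$ is at least $2|G|$. In our application $G$ is a $2$-group, and then a product of $N$ elements $u^H$ has all marks divisible by $2|G|$, so it lies in $2\mathbb A(G)$. For general $G$, such a product multiplied by the odd part of $|G|$ lies in $2\mathbb A(G)$, and hence so does the product itself. Thus $\Phi(I^NM)\subset2M'$.

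By the theorem just quoted, the map $M\to M'/2M'$ factors through $\pi_\Gamma^V(Y\times L)$ for a finite subcomplex $L\subset EH$. The resulting homomorphism sends $e(V)$ to the class of $e(V^H)$, which is non-zero in $M'/2M'$.
\end{proof}

\begin{proposition}\label{PropBundle}
Let $w_1,w_2,\ldots$ be powers of $2$. There are a compact metrizable space $X$ and Hermitian vector bundles $W_j$ of rank $w_j$ over $X$ such that, for every $n$, each self-adjoint section of $\End(W_1\otimes\cdots\otimes W_n)$ is a scalar at some point of $X$.
\end{proposition}

\begin{proof}
Let $H_j$ be a finite $2$-group with an irreducible unitary representation on $\C^{w_j}$; a direct power of the dihedral group of order $8$ will do. The group $G_n=H_1\times\cdots\times H_n$ acts by conjugation on the space $V_n$ of traceless self-adjoint operators on $\C^{w_1}\otimes\cdots\otimes\C^{w_n}$. By Schur's lemma, $V_{n+1}^{H_{n+1}}=V_n$.

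For the trivial group and $V_0=0$, the Euler class on a point is $1\in\Z$. So Lemma \ref{LemSegal} gives, inductively, finite free $H_j$-CW complexes $L_j$ with
\[
e(V_n)\notin2\pi_{G_n}^{V_n}(L_1\times\cdots\times L_n)\qquad\text{for all }n.
\]
Let $X=\prod_{j\ge1}L_j/H_j$, and let $W_j$ be the pull-back of $L_j\times_{H_j}\C^{w_j}$. Given a self-adjoint section, fix all coordinates after the $n$-th and take the traceless part. The result is a $G_n$-map $L_1\times\cdots\times L_n\to V_n$, which has a zero because $e(V_n)\ne0$.
\end{proof}

\section{Subhomogeneous models and simple limits}\label{Sec5}

In this section we turn the bundles into C$^*$-algebras. We first build a non-simple model, whose extreme boundary can be made zero-dimensional by splitting off small corners over closed sets. We then make it simple by point evaluations of small trace, in the manner of Goodearl \cite{Goo}, while enlarging its trace space.

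Fix $c\in\N$, and take $X$ and $W_j$ from Proposition \ref{PropBundle} with $w_j=2^{j+c}$. Let $\widetilde W_j=W_j\oplus\C^j$, and let $q_j$ be the projection onto the trivial summand $\C^j$. Its normalized trace $t_j=j/(w_j+j)$ satisfies
\[
t:=\sum_jt_j\le2^{1-c}.
\]
Let $D_j\subset X$ be closed sets, with $D_j=\emptyset$ for even $j$. Define $B_n$ to be the algebra of continuous sections $a$ of $\End(\widetilde W_1\otimes\cdots\otimes\widetilde W_n)$ such that
\[
[a(x),q_j(x)]=0\qquad\text{whenever }j\le n\text{ and }x\in D_j,
\]
where $q_j$ acts on the $j$-th tensor factor. We embed $B_n$ in $B_{n+1}$ by $a\mapsto a\otimes1$, and put $B=\varinjlim B_n$ and $S=T(B)$. The centre of $B$ contains $C(X)$. The fibre $B_n(x)$ is the commutant of those $q_j(x)$ with $j\le n$ and $x\in D_j$, since the remaining $D_j$ miss a neighbourhood of $x$. We write $\tr_x$ for the normalized trace at $x$.

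\begin{lemma}\label{LemModel}
\
\begin{enumerate}
\item For each self-adjoint contraction $a\in B_n$ there is $\tau\in T(B_n)$ with $\|a-\tau(a)1\|_\tau^2\le8t$.
\item The restriction map $S\to T(B_n)$ has a continuous affine section $s_n$.
\item If $n$ is even and $r\le n$, then $B_n\cap B_{n-1}'$ contains a copy of $M_r$ whose unit $q$ is full in $B_n$ and satisfies $\tau(q)\le t_n$ for all $\tau\in T(B_n)$.
\item If every $D_j$ is empty, then $\de S$ is homeomorphic to $X$.
\item If the $D_j$ include the closures of all members of a countable base of $X$, then $\de S$ is zero-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The projection $P=\prod_{j\le n}(1-q_j)$ has range $W_1\otimes\cdots\otimes W_n$, and $\tr_x(1-P)\le t$. By Proposition \ref{PropBundle} there are $x\in X$ and $\lambda\in[-1,1]$ such that $b=a-\lambda1$ satisfies $(PbP)(x)=0$. At $x$ we then have $b=(1-P)b+Pb(1-P)$. The two terms are orthogonal for $\tr_x$, and $\|b\|\le2$, so $\tr_x(b^2)\le8t$. Take $\tau=\tr_x$.

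(ii) Normalized partial traces define a conditional expectation $\mathbb E_n:B\to B_n$. Put $s_n(\sigma)=\sigma\circ\mathbb E_n$. An extreme trace $\sigma$ on $B_n$ has the form $\tr_x(p\,\cdot\,)/\tr_x(p)$ with $p$ a minimal central projection of $B_n(x)$. This $p$ stays central in $B_m(x)$ for $m\ge n$, and $s_n(\sigma)$ is given there by the same formula. So $s_n(\sigma)$ is tracial for extreme $\sigma$, and hence for all $\sigma$.

(iii) Since $D_n=\emptyset$, all sections of $\End(\widetilde W_n)$ belong to $B_n\cap B_{n-1}'$, and they form a unital homogeneous subalgebra. Take the constant operators on $\C^r\subset\C^n$.

(iv), (v) Let $\tau\in\de S$. Its GNS representation is factorial, so $\tau$ restricts on $C(X)$ to evaluation at a point $x$. If $x\in D_j$, then $q_j$ is central in this representation, so $\tau(q_j)\in\{0,1\}$. In that case let $p_j$ be whichever of $q_j$ and $1-q_j$ has trace $1$. If $x\notin D_j$, let $p_j=1$. Then $p=p_1\cdots p_n$ is a minimal central projection of $B_n(x)$ with $\tau(p)=1$, and so
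\begin{equation}\label{EqTrace}
\tau(a)=\tr_x(pa)/\tr_x(p),\qquad a\in B_n.
\end{equation}
If all $D_j$ are empty, this says that $\tau=\tr_x$. Each $\tr_x$ is then the only trace lying over $x$, so it is extreme, and (iv) follows.

In general, \eqref{EqTrace} shows that $\tau(q_j)=t_j\in(0,1)$ when $x\notin D_j$. Thus we have a continuous map
\[
\kappa:\de S\to\prod_j\{0,t_j,1\},\qquad\kappa(\tau)=(\tau(q_j))_j,
\]
and $\tau(q_j)$ determines both $p_j$ and whether $x\in D_j$. Suppose that $\kappa(\tau_i)\to\kappa(\tau)$, where $\tau_i$ lies over $x_i$. Every $D_j$ containing $x$ eventually contains $x_i$. Under the hypothesis of (v) this forces $x_i\to x$. For each $n$ the projections $p_1,\dots,p_n$ attached to $\tau_i$ eventually equal those attached to $\tau$, so $\tau_i\to\tau$ by \eqref{EqTrace}. Hence $\kappa$ is a topological embedding into a Cantor set.
\end{proof}

We shall use Lazar's selection theorem \cite{Laz}. Let $\Phi$ be a lower semicontinuous map from a Choquet simplex to the non-empty closed convex subsets of a Fr\'echet space, such that $\lambda\Phi(x)+(1-\lambda)\Phi(y)\subset\Phi(\lambda x+(1-\lambda)y)$ for $0<\lambda<1$. Then $\Phi$ has a continuous affine selection. Metrizable compact convex sets will be regarded as subsets of $\ell^2$.

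\begin{proposition}\label{PropSimple}
Let $T$ be a metrizable Choquet simplex containing $S$ as a closed face. Then there is a unital separable simple infinite-dimensional approximately subhomogeneous C$^*$-algebra $A$ with $T(A)\cong T$, in which every self-adjoint contraction $a$ satisfies $\|a-\tau(a)1\|_\tau^2\le8t$ for some $\tau\in T(A)$.
\end{proposition}

\begin{proof}
We construct algebras $A_n=B_{m_n}\oplus F_n$ with $F_n$ finite-dimensional, unital $*$-homomorphisms $\phi_n:A_n\to A_{n+1}$, and continuous affine maps $\theta_n:T\to T(A_n)$ and $\beta_{n+1}:T(A_{n+1})\to T$. We require that $\theta_n(\tau)(b,f)=\tau(b)$ for $\tau\in S$. Begin with $A_1=B_1$. Let $\theta_1$ be a selection of the map equal to $\{\tau|_{B_1}\}$ for $\tau\in S$ and to $T(B_1)$ elsewhere.

Suppose that $A_n$ and $\theta_n$ have been constructed, and let a finite set $G\subset A_n$ and $\eta>0$ be given. Choose a unital representation $\rho:A_n\to M_r$ with $\|\rho(a)\|\ge\|a\|/2$ for $a\in G$. The maps $\tau\mapsto s_m(\tau|_{B_m})$ converge to the identity uniformly on $S$. So we can choose an even $m=m_{n+1}>\max\{m_n,r\}$ such that
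\[
2t_m\|a\|<\eta\quad(a\in G),\qquad\|s_m(\tau|_{B_m})-\tau\|<\eta\quad(\tau\in S).
\]
Choose $\tau_1,\dots,\tau_l\in T$ whose open $\eta$-balls cover $T$, and put $\Sigma=T(B_m\oplus\C^l)$. Let $\beta_{n+1}:\Sigma\to T$ be the affine map which equals $s_m$ on $T(B_m)$ and sends the $i$-th remaining vertex to $\tau_i$. Define
\[
\Phi(\tau)=\begin{cases}\{\tau|_{B_m}\},&\tau\in S,\\[2pt]
\overline{\{\sigma\in\Sigma:\|\beta_{n+1}(\sigma)-\tau\|<\eta\}},&\tau\notin S.\end{cases}
\]
For $\tau\in S$ the point $\tau|_{B_m}$ satisfies the strict inequality in the second line. Since $S$ is a closed face, it follows that $\Phi$ satisfies the hypotheses of Lazar's theorem. Let $\theta_{n+1}$ be a selection. Then
\begin{equation}\label{EqInt1}
\|\beta_{n+1}\theta_{n+1}(\tau)-\tau\|\le\eta,\qquad\tau\in T.
\end{equation}

As $A_n$ is subhomogeneous, the normalized traces of its finite-dimensional representations are dense in $T(A_n)$. Choose unital representations $\pi_i:A_n\to M_{r_i}$ such that $|\tr\pi_i(a)-\theta_n(\tau_i)(a)|<\eta$ for $a\in G$. Taking a large multiple and adding $\rho$, we may assume that each $\pi_i$ contains $\rho$. Put $F_{n+1}=\bigoplus_iM_{r_i}$, so that $T(A_{n+1})=\Sigma$. Identify the target $M_r$ of $\rho$ with the subalgebra of $B_m$ from Lemma \ref{LemModel}(iii), with unit $q$. For $a=(b,f)\in A_n$ set
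\[
\phi_n(a)=\big((1-q)b+\rho(a),\ \pi_1(a),\dots,\pi_l(a)\big).
\]
For $\sigma\in T(B_m)$ we have $\theta_n\beta_{n+1}(\sigma)(a)=\sigma(b)$, which differs from $\sigma(\phi_n(a))$ by at most $2t_m\|a\|$. Together with the choice of the $\pi_i$, this gives
\begin{equation}\label{EqInt2}
|\sigma(\phi_n(a))-\theta_n\beta_{n+1}(\sigma)(a)|\le\eta,\qquad\sigma\in T(A_{n+1}),\ a\in G.
\end{equation}
Moreover, $\phi_n(a)$ is full in $A_{n+1}$ whenever $\rho(a)\ne0$. This completes the inductive step. Let $A=\varinjlim(A_n,\phi_n)$.

We now specify the choices of $G$ and $\eta$. Consider the unital positive maps
\[
\Aff T(A_n)\xrightarrow{\ \theta_n^*\ }\Aff T\xrightarrow{\ \beta_{n+1}^*\ }\Aff T(A_{n+1})\xrightarrow{\ \theta_{n+1}^*\ }\Aff T.
\]
By \eqref{EqInt1} and \eqref{EqInt2}, we can make $\theta_{n+1}^*\beta_{n+1}^*$ agree with the identity, and $\beta_{n+1}^*\theta_n^*$ agree with the map induced by $\phi_n$, to within $2^{-n}$ on any finite sets fixed before the $n$-th step. Let these sets contain the images of the earlier ones and exhaust dense sequences. We obtain an approximate intertwining in Elliott's sense. It yields an isomorphism of order unit spaces $\Aff T(A)=\varinjlim\Aff T(A_n)\cong\Aff T$, so $T(A)\cong T$.

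At the $n$-th step we also put into $G$ the images of the first $n$ terms of fixed dense sequences in $A_1,\dots,A_n$. If $a\in A_j$ has non-zero image in $A$, approximation by these terms shows that its image in some $A_n$ is not annihilated by the corresponding $\rho$. Hence $a$ is full in $A$, and $A$ is simple. Each $B_{m_n}$ embeds in $A$ because $b\mapsto(1-q)b$ is injective, so $A$ is infinite-dimensional.

Finally, let $a\in A_j$ be a self-adjoint contraction, with image $a_n$ in $A_n$ for $n\geq j$. By Lemma \ref{LemModel}(i), the compact sets
\[
\{\sigma\in T(A_n):\sigma(a_n^2)-\sigma(a_n)^2\le8t\}
\]
are non-empty. They form an inverse system, and a point of its limit is the required trace on $A$. The assertion extends to all self-adjoint contractions by density and the compactness of $T(A)$.
\end{proof}

\section{Simplices with a prescribed boundary and face}\label{Sec6}

Haydon \cite{Hay} proved that every Polish space is the extreme boundary of a simplex. We need a relative version in which a closed face is given in advance. As in his proof, unwanted points of a compactification are made into averages of nearby points.

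\begin{proposition}\label{PropHaydon}
Let $E$ be a Polish space and $S$ a metrizable Choquet simplex. Suppose that $g$ is a homeomorphism from a non-empty closed subset $E_0\subset E$ onto $\de S$. Then there is a metrizable Choquet simplex $T$ with $\de T$ homeomorphic to $E$ which contains $S$ as a closed face.
\end{proposition}

\begin{proof}
Extend $g$ to a continuous map $E\to S$ by Dugundji's theorem. Embed $E$ in the Hilbert cube $Q$, and let $Z$ be the closure in $Q\times S$ of the graph of $g$. Then $E$ is a dense $G_\delta$ in $Z$, and $g$ extends continuously to $Z$. Fix a metric $d\le1$ on $Z$, and write $Z\setminus E=\bigcup_{n\ge0}C_n$ with $C_n$ compact. Let $K_0$ be the closure of $E_0$, so that $K_0\cap E=E_0$. Note that
\begin{equation}\label{EqRem}
g(z)\notin\de S\qquad\text{for }z\in K_0\setminus E_0.
\end{equation}
Indeed, if $e_i\to z$ and $g(z)=g(e)$ with $e_i,e\in E_0$, then $g(e_i)\to g(e)$, so $e_i\to e$ and $z=e$.

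\medskip
\emph{Averaging operators.} Let $(f_j)_{j\ge0}$ be dense in the space $C(Z)$ of real functions. We construct closed sets $K_0\subset K_1\subset\cdots$ and unital positive operators $R_n$ on $C(Z)$. Suppose that $K_n$ and $R_0,\dots,R_{n-1}$ are given, and put $U_n=Z\setminus K_n$. Choose $0<\eta_n\le2^{-n-2}$ so that each of the finitely many functions
\[
R_{n-1}\cdots R_mf_j,\qquad 0\le j,m\le n,
\]
varies by at most $2^{-n}$ over distances at most $\eta_n$. (For $m=n$ this function is $f_j$.)

For $y\in E\cap U_n$ consider the open ball with centre $y$ and radius $r_y=\eta_nd(y,K_n)/2$. Every $z$ in this ball satisfies
\begin{equation}\label{EqMove}
d(z,y)\le\eta_nd(z,K_n).
\end{equation}
These balls cover $U_n$, and each non-isolated point of $U_n$ lies in infinitely many of them. Take a finite subfamily for each of the compact sets $\{2^{-i-1}\le d(\cdot,K_n)\le2^{-i}\}$. In this way we find a set of centres $N_n\subset E\cap U_n$ whose balls are locally finite in $U_n$, cover $U_n$, and cover each non-isolated point at least twice. Normalizing the weights $(r_y-d(z,y))_+/d(z,y)$ gives a partition of unity $(u_y)_{y\in N_n}$ on $U_n$ with $u_y(y)=1$. Points outside $E$ are not isolated, so at each point of $U_n\setminus E$ at least two of the $u_y$ are non-zero. Put
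\[
R_nf=f\ \text{ on }K_n,\qquad R_nf=\sum_{y\in N_n}f(y)u_y\ \text{ on }U_n,\qquad K_{n+1}=K_n\cup N_n\cup C_n.
\]
The set $K_{n+1}$ is closed, and $R_nf$ is continuous by \eqref{EqMove}. The function $R_nf$ agrees with $f$ on $K_n\cup N_n$ and depends only on the restriction of $f$ to that set.

By the choice of $\eta_n$, the strong limits $\Pi_m=\lim_nR_n\cdots R_m$ exist, and $\Pi_m\to{\rm id}$ strongly. They satisfy
\[
\Pi_m=\Pi_{m+1}R_m,\qquad\Pi_mf=f\text{ on }K_m,\qquad\Pi_mf=R_n\cdots R_mf\text{ on }K_{n+1}\quad(n\ge m).
\]

\medskip
\emph{A function space.} Let $\cH$ be the closed unital subspace of those $f\in C(Z)$ such that $f|_{K_0}=h\circ g|_{K_0}$ for some $h\in\Aff S$, and
\[
f=R_nf\quad\text{on }K_{n+1}\qquad\text{for all }n\ge0.
\]
Any function $\Pi_mf$ satisfies the displayed condition for $n\ge m$, while the conditions for $n<m$ involve only values on $K_m$. Therefore
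\begin{equation}\label{EqH}
\Pi_0(h\circ g)\in\cH\ \text{ for }h\in\Aff S,\qquad\Pi_mf\in\cH\ \text{ if }f|_{K_m}=0.
\end{equation}

We claim that a finite signed measure $\nu$ which is concentrated on $E$ and annihilates $\cH$ must be zero. For $z\in K_m$ we have $\Pi_m^*\delta_z=\delta_z$. For $z\notin K_m$, \eqref{EqMove} and $\prod_n(1-\eta_n)\ge1/2$ show that $\Pi_m^*\delta_z$ is supported at distance at least $d(z,K_m)/2$ from $K_m$. So $\Pi_m^*\nu$ and $\nu$ agree on $K_m$. By \eqref{EqH}, $\Pi_m^*\nu$ vanishes off $K_m$. Hence $\Pi_m^*\nu=\nu|_{K_m}$, and
\[
\nu|_{K_m}=R_m^*\Pi_{m+1}^*\nu=R_m^*(\nu|_{K_{m+1}})=\nu|_{K_{m+1}}.
\]
The last equality holds because $K_{m+1}\cap E\subset K_m\cup N_m$. It follows that $\nu=\lim_m\Pi_m^*\nu=\nu|_{K_0}$ is concentrated on $E_0$. Now $g_*\nu$ is concentrated on $\de S$ and annihilates $\Aff S$ by \eqref{EqH}. Since $S$ is a simplex, $\nu=0$.

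\medskip
\emph{The simplex.} Let $T$ be the state space of $\cH$ and $\iota:Z\to T$ the evaluation map, so that $\de T\subset\iota(Z)$. By the claim, $\iota$ is injective on $E$.

For $z\notin E$, the state $\iota(z)$ is represented by a probability measure on $E$ which is not a point mass. If $z\in K_0$, use \eqref{EqRem} and the boundary measure of $g(z)$. If $z\in K_{n+1}\setminus K_n$, use $\sum_yu_y(z)\delta_y$. So $\iota(z)$ is not extreme, and $\de T\subset\iota(E)$.

By Choquet's theorem, every state is represented by a probability measure on $\iota^{-1}(\de T)\subset E$. By the claim, it has only one representing measure on $E$. Thus $T$ is a simplex, and uniqueness applied to point masses gives $\iota^{-1}(\de T)=E$. Since $Z$ is compact, the restriction of $\iota$ to this full preimage is a closed map onto $\de T$. It is therefore a homeomorphism.

Finally, restriction to $K_0$ defines a unital positive map $\cH\to\Aff S$, which is onto by \eqref{EqH}. Its dual identifies $S$ with the set of states whose representing measure is concentrated on $E_0$. This set is a closed face of $T$.
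\end{proof}

\section{Proof of the main theorem}\label{Sec7}

It remains to assemble the results above.

\begin{proof}[Proof of Theorem \ref{MainThm}(i)]
The boundary $\de T(A)$ is a countable union of compact sets, each of which has property C. By Propositions \ref{PropC} and \ref{PropSum}, $T(A)$ is a McDuff set for every $k$. As $A$ is separable, we obtain an order zero map $\varphi:M_k\to\Atcentral$ with $\varphi(1)=1$. A unital order zero map is a $*$-homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}(ii)]
In Section \ref{Sec5} choose $c$ so large that $8t\le\eps^2$.

If $E$ contains the Hilbert cube, take all $D_j$ empty. Then $\de S\cong X$ is compact and metrizable, so it is homeomorphic to a closed subset of $E$.

If $E$ is not $\sigma$-compact, then by Hurewicz's theorem it contains a closed copy of $\N^\N$ \cite[Theorem 7.10]{Kec}. Choose the $D_j$ as in Lemma \ref{LemModel}(v). Then $\de S$ is a zero-dimensional Polish space, so it is homeomorphic to a closed subset of $\N^\N$ \cite[Theorem 7.8]{Kec}, and hence to one of $E$.

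In both cases, Proposition \ref{PropHaydon} gives a simplex $T$ with boundary $E$ and closed face $S$. Proposition \ref{PropSimple} then gives an approximately subhomogeneous $A\in\mathcal C(E)$ satisfying \eqref{EqVar}.

Let $a$ be a self-adjoint contraction in $\Atinfty$, or in a uniform tracial ultrapower of $A$. Represent it by self-adjoint contractions $a_n$, and choose a trace $\tau_n$ for $a_n$ by \eqref{EqVar}. Along a free ultrafilter (the given one, in the second case) these define a limit trace $\tau$ with
\[
\tau(a^2)-\tau(a)^2\le\eps^2<1/4.
\]
For $k\ge2$, the algebra $M_k$ contains a self-adjoint contraction $a$ with $\tr(a)=0$ and $\tr(a^2)\ge2/3$. So it cannot embed unitally in $\Atinfty$. Uniform property $\Gamma$ would provide a projection $p$ with trace $1/2$ in every limit trace, and $a=2p-1$ excludes this.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorIff}]
The implication (i)$\Rightarrow$(ii) was recalled in the introduction. The implications (ii)$\Rightarrow$(iii) and (iii)$\Rightarrow$(i) are parts (ii) and (i) of Theorem \ref{MainThm}, respectively.
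\end{proof}

\begin{proof}[Proof of Corollary \ref{CorBundle}]
Apply Theorem \ref{MainThm}(ii) to the Hilbert cube $Q$. By \cite[Theorem 3]{Oza}, the uniform tracial completion $\mathcal M$ of $A$ is a strictly separable W$^*$-bundle over $\de T(A)\cong Q$ with fibres $\pi_\tau(A)''$. These are all isomorphic to $\mathcal R$ by Connes' theorem. If $\mathcal M$ were trivial, it would contain $M_2$ unitally. But $\mathcal M$ is by construction a unital subalgebra of $\Atinfty$, which contains no unital copy of $M_2$.
\end{proof}

\end{document}
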